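\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\hE}{\widehat{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Convergent perturbation series]
{Convergent perturbation series of polynomial oscillators and quasi-exact solvability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The convergent Rayleigh--Schr\"odinger series are determined for one-dimensional Schr\"odinger operators whose potential is a polynomial of fixed degree, with complex coefficients that are holomorphic in $\hbar$. The series of a level at a non-degenerate well converges if and only if, at that energy, the equation has a solution which is a polynomial times the exponential of a polynomial. In every other case the Borel transform of the series has a positive and finite radius of convergence. Thus the mechanism behind the examples of Herbst and Simon is the only one. The proof rests on a rigidity theorem for coincidences between subdominant solutions that hold identically in $\hbar$. As applications, we find all convergent levels of the tilted double well and of the sextic oscillator, and we characterize Ackerberg--O'Malley resonance for a class of polynomial equations.
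\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Since Dyson's argument \cite{Dy}, \textbf{perturbation series} have been expected to diverge. For the quartic oscillator and its relatives this is a theorem, and the factorial growth of the coefficients is known in detail \cite{BW,HaS,Ja,Sim}. However, Herbst and Simon \cite{HS} found sextic oscillators for which the series of the ground state converges. Their potentials depend on $\hbar$, and they are \textbf{quasi-exactly solvable}: the equation has a solution of the form $Pe^{W}$ with polynomials $P$ and $W$. Many such potentials are now known \cite{Tu}.

This raises the converse problem: \emph{can a perturbation series converge for any other reason?} Cicuta \cite[Section~4]{Ci} asked whether the radius of convergence drops to zero whenever the integer parameter of a quasi-exactly solvable family is moved off the integers. Koz\c{c}az, Sulejmanpasic, Tanizaki and \"Unsal \cite[Section~1]{KSTU} asked in general when perturbation theory converges. For two model families they related convergence to quasi-exact solvability by instanton calculus and by computation.

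We solve this problem for polynomial potentials. Let
$$
V(x,\hbar)=V_0(x)+\hbar V_1(x)+\hbar^2V_2(x)+\cdots
$$
be a polynomial in $x$ whose coefficients are holomorphic near $\hbar=0$. We assume that
\begin{equation}\label{assumption}
\deg_xV=\deg V_0=d\ge 3,\qquad V_0(x)=\omega^2x^2+O(x^3),\quad \omega\in\bC\setminus\{0\},
\end{equation}
and we fix the square root $\omega$. No condition is imposed on the other zeros of $V_0$. Consider
\begin{equation}\label{Sch}
-\hbar^2\psi''+V(x,\hbar)\psi=\hbar E\psi ,
\end{equation}
and put $x=(\hbar/\omega)^{1/2}z$. For each $n\ge0$ there is exactly one formal series $E$ for which \eqref{Sch} has a formal solution
\begin{equation}\label{formal}
\psi=e^{-z^2/2}\sum_{j\ge0}\hbar^{j/2}P_j(z),\qquad P_j\in\bC[z],\quad \deg P_0=n.
\end{equation}
Here $P_0$ is necessarily a multiple of the Hermite polynomial $H_n$. This series is the \textbf{Rayleigh--Schr\"odinger series} of level $n$. It contains only integral powers of $\hbar$ (see \cite[Section~2]{SU}):
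$$
\hE_n(\hbar)=\sum_{k\ge0}E_{n,k}\hbar^k,\qquad E_{n,0}=(2n+1)\omega+V_1(0).
$$

\begin{thm}[Main results]\label{thm:main}
Assume \eqref{assumption}, let $n\ge 0$, and put
$$
\rho_n=\limsup_{k\to\infty}\big(|E_{n,k}|/k!\big)^{1/k}.
$$
\begin{itemize}
\item The number $\rho_n$ is finite, and the following are equivalent.
\begin{enumerate}
\item[(a)] The series $\hE_n$ converges near $\hbar=0$.
\item[(b)] $\rho_n=0$.
\item[(c)] There are $F,P\in\bC[[\hbar]][x]$ with $P\neq0$ such that
\begin{equation}\label{elementary}
\psi=P(x,\hbar)\exp\Big(-\frac1\hbar\int_0^xF\,dx\Big)
\end{equation}
solves \eqref{Sch} with $E=\hE_n$.
\end{enumerate}
\item If these conditions hold, then $F$ and $P$ can be taken holomorphic in $\hbar$. Moreover $V_0=F(x,0)^2$, $F'(0,0)=\omega$, the degree $J$ of $P$ is at least $n$, and for one branch of the root
\begin{equation}\label{residue}
\sqrt{V(x,\hbar)}=F(x,\hbar)-\Big(J+\frac d4\Big)\frac{\hbar}{x}+O(x^{-2}),\qquad x\to\infty .
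\end{equation}
\end{itemize}
\end{thm}

\begin{rem}
By \eqref{residue}, the potential determines $J$, so only finitely many levels can have a convergent series. Every level diverges factorially if $V_0$ is not a square. The same holds if $V$ does not depend on $\hbar$, because \eqref{residue} is then impossible. The solution \eqref{elementary} need not be square integrable.
\end{rem}

\begin{rem}
The implication (c)$\Rightarrow$(a) is the known source of convergent series, and Gevrey bounds such as $\rho_n<\infty$ are familiar. The content of the theorem is (b)$\Rightarrow$(a)$\Rightarrow$(c). Exact WKB analysis \cite{DDP} describes the large-order behavior of $E_{n,k}$ by a sum over instantons. To deduce divergence from such a sum, one has to rule out that its terms vanish or cancel each other, and they do vanish in the convergent examples. Our argument does not evaluate any instanton contribution.
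\end{rem}

\begin{rem}
Several tools are borrowed. Subdominant solutions are due to Sibuya \cite{Si}, and their coincidences are the basis of the work of Eremenko and Gabrielov on spectral loci \cite{EG}. Placing them at the vertices of a polygon, cut up according to the trajectories of a quadratic differential, is the WKB triangulation of \cite{GMN}; we allow multiple zeros. The use of exponentially small differences between sectorial functions at a turning point goes back to \cite{Si2}.
\end{rem}

\subsection{Some families of oscillators}

Table~\ref{tab} lists what the theorem gives for three families, with $\omega=1$ and $\zeta,\mu\in\bC$. The second row proves the dichotomy stated in \cite[Section~1.2]{KSTU} for the tilted double well. The trigonometric model of that paper is outside our scope. The third row answers the question of \cite{Ci} for the sextic family, and its case $\mu=n=0$ is an example of \cite{HS}.

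\begin{table}[htb]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
Family & $V(x,\hbar)$ & $\hE_n$ converges\\
\hline\hline
Independent of $\hbar$ & $x^2+\cdots$, of degree $\ge3$ & never\\
\hline
Tilted double well & $x^2(1-x)^2-\zeta\hbar(1-2x)$ & iff $\zeta-n\in\{1,2,3,\dots\}$\\
\hline
Sextic & $x^2(1+x^2)^2-(2\mu+3)\hbar x^2$ & iff $\mu-n\in\{0,2,4,\dots\}$\\
\hline
\end{tabular}
\medskip
\caption{Convergent levels. All other levels have $0<\rho_n<\infty$.}
\label{tab}
\end{table}

The theorem also applies to \textbf{resonance} in the sense of Ackerberg and O'Malley \cite{AO}. Resonance is governed by Matkowsky's condition, which asks for a formal solution without poles at the turning point (see \cite{FS}). This is an infinite sequence of conditions on the coefficients. In the following situation it reduces to finite-dimensional linear algebra.

\begin{cor}\label{cor:AO}
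Let $f$ and $g$ be polynomials in $x$ with coefficients holomorphic near $\hbar=0$. Suppose that $\deg_xf=\deg f(x,0)\ge2$, that $\deg_xg<\deg_xf$, and that $f(x,0)$ has a simple zero at $x=0$. Then
\begin{equation}\label{AO}
\hbar y''-f(x,\hbar)y'+g(x,\hbar)y=0
\end{equation}
has a non-zero solution in $\bC[[x,\hbar]]$ if and only if it has a non-zero solution that is polynomial in $x$ and holomorphic in $\hbar$.
\end{cor}

Section~\ref{sect:cubic} shows the idea in the lowest degrees. Section~\ref{sect:subdominant} collects the analytic tools. In Section~\ref{sect:polygon} we compare subdominant solutions at the zeros of the potential, and in Section~\ref{sect:rigidity} we prove the rigidity theorem. Theorem~\ref{thm:main} is proved in Section~\ref{sect:proof}. The table and Corollary~\ref{cor:AO} are derived in Section~\ref{sect:examples}.

\section{A first look at the cubic and quartic oscillators}
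\label{sect:cubic}

This section is an outline, and nothing in it is used later. Take $V=x^2+x^3$. There are five sectors at $x=\infty$. In each of them the decaying solutions of \eqref{Sch} form a line $\ell_a$, $a\in\bZ/5\bZ$, and neighboring lines are distinct.

Suppose that $\hE_n$ converges. Then its sum is an exact eigenvalue for some pair of sectors, so two of the five lines coincide for all small $\hbar$. In a pentagon this means that $\ell_a=\ell_{a+2}$ for some $a$. Now let $\hbar$ go once around the origin. The equation returns to itself, while the sectors advance by two steps. Hence $\ell_{a+2}=\ell_{a+4}=\ell_{a-1}$, so that $\ell_a=\ell_{a-1}$. This is a contradiction.

For a quartic potential there are six sectors. A coincidence $\ell_a=\ell_{a+2}$ now gives a solution that decays in every second sector, and such a solution has the form \eqref{elementary}. But there is a second possibility, $\ell_a=\ell_{a+3}$, which makes the sequence of lines periodic. It has to be excluded by a local argument at the well.

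In higher degree, going around $\hbar=0$ leaves many more patterns open. Theorem~\ref{thm:rigidity} shows that every pattern is of one of the two kinds just seen.

\section{Subdominant solutions}
\label{sect:subdominant}

In Sections~\ref{sect:subdominant}--\ref{sect:rigidity} we study
\begin{equation}\label{Q}
\hbar^2\psi''=Q(x,\hbar)\psi .
\end{equation}
Here $Q$ is a polynomial in $x$ of degree $d$ with coefficients holomorphic near $\hbar=0$, and its leading coefficient $q(\hbar)$ satisfies $q(0)\ne0$. We assume that $Q_0=Q(\cdot,0)$ has at least two distinct zeros. Put $N=d+2$, and write
$$
[\psi,\chi]=\hbar(\psi\chi'-\psi'\chi)
$$
for the Wronskian.

We let $\hbar$ vary on the universal cover of a small punctured disc, so that $\arg\hbar\in\bR$. For $a\in\bZ$ consider the sector
$$
S_a=\big\{x:\ |N\arg x+\arg q(\hbar)-2\arg\hbar-2\pi a|<\pi\big\}.
$$
We use the following facts from \cite[Chapter~2]{Si}. The solutions of \eqref{Q} are entire functions of finite order. Those that tend to $0$ in $S_a$ form a line $\ell_a(\hbar)$, and all others tend to $\infty$ on every closed subsector of $S_a$. The line $\ell_a$ depends holomorphically on the parameters, and $\ell_a\ne\ell_{a+1}$. A non-zero element of $\ell_a$ has finitely many zeros in each closed subsector of the sector that has the same bisector as $S_a$ and three times its opening.

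\begin{Def}
We write $a\sim a'$ if $\ell_a(\hbar)=\ell_{a'}(\hbar)$ for all $\hbar$. By the identity theorem it is enough that this holds on a non-empty open set.
\end{Def}

We have $\ell_{a+N}=\ell_a$ and $\ell_a(e^{2\pi i}\hbar)=\ell_{a+2}(\hbar)$. Therefore
\begin{equation}\label{shift}
a\sim a+N,\qquad a\not\sim a+1,\qquad a\sim a'\iff a+2\sim a'+2 .
\end{equation}

\begin{lem}\label{lem:elementary}
If $a\sim a+2$ for some $a$, then for every small $\hbar\neq0$ equation \eqref{Q} has a non-zero solution $Pe^W$ with polynomials $P$ and $W$.
\end{lem}

\begin{proof}
By \eqref{shift}, a non-zero element of $\ell_a$ lies in $\ell_{a+2j}$ for every $j$. So it has finitely many zeros, and Hadamard's factorization theorem applies.
\end{proof}

We need only the first term of the WKB approximation.

\begin{lem}\label{lem:WKB}
Let $\gamma$ be a piecewise smooth path that tends to $\infty$ in a closed subsector of $S_a$ and on which $Q\ne0$. Let $0<\kappa\le1$. Suppose that for a continuous branch of $\sqrt Q$ on $\gamma$
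$$
\re\big(\sqrt Q\,dx/\hbar\big)\ge\kappa\,\big|\sqrt Q\,dx/\hbar\big|,
\qquad
\eta:=\sup_\gamma\big|\hbar Q'Q^{-3/2}\big|\le\kappa^2/2 .
$$
Then a non-zero $Y\in\ell_a$ has no zero on $\gamma$, and $\hbar Y'/Y=-\sqrt Q\,(1+u)$ there, with $|u|\le\eta/\kappa$.
\end{lem}

\begin{proof}
Put $s=\int\sqrt Q\,dx/\hbar$ and $g=\frac12\hbar Q'Q^{-3/2}$. The Riccati equation for $\hbar Y'/Y$ becomes $du/ds=2u+u^2-g(1+u)$. It is implied by
$$
u(s)=-\int_s^\infty e^{-2(s'-s)}\big(u^2-g(1+u)\big)\,ds',
$$
where the integral is taken along $\gamma$. The kernel has $L^1$-norm at most $1/(2\kappa)$. Hence the right-hand side maps the ball $\sup|u|\le\eta/\kappa$ to itself, with Lipschitz constant at most $\eta/\kappa^2+\eta/(4\kappa)<1$. Its fixed point satisfies $|u|\le\kappa/2$. The corresponding solution therefore decays along $\gamma$, so it spans $\ell_a$.
\end{proof}

From now on, a function on an open sector of the $\hbar$-surface is defined for small $|\hbar|$ on each closed subsector, and estimates are uniform on closed subsectors. \emph{Exponentially small} means $O(e^{-c/|\hbar|})$ for some $c>0$. For $\theta\in\bR$ and an interval $I$ we put
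$$
\Sigma_\theta=\{|\arg\hbar-\theta|<\pi/2\},\qquad \Sigma_I=\bigcup_{\theta\in I}\Sigma_\theta .
$$

\begin{lem}\label{lem:PL}
Let $f\not\equiv0$ be holomorphic on a sector of opening greater than $\pi$, with $\log|f|\le O(1/|\hbar|)$. Put $h(\vartheta)=\limsup_{r\to0}r\log|f(re^{i\vartheta})|$. Then $h>-\infty$ everywhere. If $h\le0$ everywhere, then $h\equiv0$.
\end{lem}

\begin{proof}
The indicator $h$ is trigonometrically convex \cite[Lecture~8]{Le}. That is,
$$
h(\vartheta_2)\sin(\vartheta_3-\vartheta_1)\le h(\vartheta_1)\sin(\vartheta_3-\vartheta_2)+h(\vartheta_3)\sin(\vartheta_2-\vartheta_1)
$$
for $\vartheta_1<\vartheta_2<\vartheta_3<\vartheta_1+\pi$. So if either assertion fails, then $h<0$ everywhere. By the Phragm\'en--Lindel\"of principle, $f$ is then exponentially small on a closed sector of opening greater than $\pi$. Watson's lemma \cite{Ba} gives $f\equiv0$.
\end{proof}

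\section{Geometry of the Stokes polygon}
\label{sect:polygon}

\subsection{Cells and sides}

A \textbf{$\theta$-trajectory} is a maximal curve, avoiding the zeros of $Q_0$, along which $e^{-i\theta}\sqrt{Q_0}\,dx$ is real. We call $\theta\in\bR$ \textbf{regular} if no $\theta$-trajectory joins two zeros. We recall the standard structure of trajectories \cite{St}.

The non-regular $\theta$ form a non-empty $\pi$-periodic set that is finite modulo $\pi$. The open intervals between them are called \textbf{chambers}. Trajectories tend to $\infty$ in $N$ directions, the \textbf{vertices}. We give the label $a$, modulo $N$, to the direction $(2\theta+2\pi a-\arg q(0))/N$.

From a zero $b$ of multiplicity $M-2$ issue $M$ critical trajectories. We number their germs counterclockwise by $i\in\bZ/M\bZ$, continuously in $\theta$. For regular $\theta$ they tend to $M$ distinct vertices $v_i(\theta)$, which depend only on the chamber. The polygon with these vertices is the \textbf{cell} of $b$. The cells dissect the $N$-gon of all vertices.

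The critical trajectories cut the plane into domains, one for each side of the dissection. Each domain is swept out by trajectories that join the two ends of its side. A boundary side corresponds to a half-plane. An \textbf{interior} side corresponds to a strip, with the zeros of the two adjacent cells on its two boundary lines. There is at least one interior side, because $Q_0$ has two distinct zeros.

The trajectories for $\theta$ and $\theta+\pi$ are the same curves, but the labels change:
\begin{equation}\label{rotate}
v_i(\theta+\pi)=v_{i+1}(\theta)-1 .
\end{equation}

We write a side as a pair of integers $(j,k)$ with $j<k<j+N$, and call $k-j$ its \textbf{length}. The cell \textbf{above} $(j,k)$ is the cell in which $k$ follows $j$ counterclockwise. If the side is interior, the other adjacent cell is \textbf{below} $(j,k)$. Its vertices lie in $[j,k]$, and it is the cell above $(k,j+N)$.

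\subsection{Distances at a zero}

For a zero $b$ of $Q_0$ put
$$
\|\psi\|_b^2=|\psi(b)|^2+|\hbar\psi'(b)|^2,\qquad
d_b(\bC\psi,\bC\chi)=\frac{|[\psi,\chi]|}{\|\psi\|_b\|\chi\|_b}.
$$
This is the chordal metric on the projective line of solutions. By Gr\"onwall's inequality, along a segment of length $r$ in a fixed disc the norm of $(\psi,\hbar\psi')$ changes by a factor between $e^{-Cr/|\hbar|}$ and $e^{Cr/|\hbar|}$.

Let $\theta$ be regular, and let $\Omega_a$ be the union of the $\theta$-trajectories that end at the vertex $a$. This is a simply connected domain. On it we choose the branch of $\sqrt{Q_0}$ for which $e^{-i\theta}\sqrt{Q_0}\,dx>0$ in the direction of $a$. Away from the zeros of $Q_0$ we have $Q/Q_0=1+O(\hbar)$ and $\hbar Q'Q^{-3/2}=O(\hbar)$ uniformly. So Lemma~\ref{lem:WKB} gives, for non-zero $Y\in\ell_a$,
\begin{equation}\label{logder}
\hbar Y'/Y=-\sqrt{Q_0}\,(1+o(1)),\qquad \hbar\to0\text{ in }\Sigma_\theta,
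\end{equation}
locally uniformly on $\Omega_a$. On the domain of a side $(j,k)$, the branches for $j$ and $k$ are opposite. Hence
\begin{equation}\label{sides}
j\not\sim k\quad\text{for every side }(j,k).
\end{equation}

Let $a$ be a vertex of the cell of $b$. Fix a point $x_0$ on the critical trajectory from $b$ to $a$, and define $Y_a^b\in\ell_a$ by $Y^b_a(x_0)=\exp(-\hbar^{-1}\int_b^{x_0}\sqrt{Q_0}\,dx)$. By \eqref{logder},
\begin{equation}\label{Yab}
Y_a^b(x)=\exp\Big(-\frac1\hbar\Big(\int_b^x\sqrt{Q_0}\,dx+o(1)\Big)\Big),\qquad x\in\Omega_a .
\end{equation}
We may take $x$ arbitrarily near $b$, so Gr\"onwall's inequality gives
\begin{equation}\label{norm}
\log\|Y_a^b\|_b=o(1/|\hbar|).
\end{equation}
The point $x_0$ stays in $\Omega_a$ when $\theta$ moves in a small interval $I$, and the same argument applies. So $Y_a^b$ is holomorphic and satisfies \eqref{norm} on $\Sigma_I$, which has opening greater than $\pi$.

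Along a sequence $\hbar\to0$, we call two lines \textbf{close} at $b$ if their distance $d_b$ is exponentially small. We call them \textbf{apart} at $b$ if $\log d_b=o(1/|\hbar|)$. If $\ell$ is close to $\ell'$ and $\ell'$ is apart from $\ell''$, then $\ell$ is apart from $\ell''$.

\begin{lem}\label{lem:apart}
Let $\theta$ be regular. Every ray in $\Sigma_\theta$ contains a sequence $\hbar\to0$ with the following property. For every zero $b$ and all vertices $a\not\sim a'$ of its cell, the lines $\ell_a$ and $\ell_{a'}$ are apart at $b$.
\end{lem}

\begin{proof}
Let $f$ be the product of the finitely many Wronskians $[Y_a^b,Y_{a'}^b]$ in question. Then $f\not\equiv0$. By \eqref{norm}, each factor is at most $e^{o(1/|\hbar|)}$ in modulus on $\Sigma_I$. By Lemma~\ref{lem:PL}, the ray contains a sequence along which $\log|f|=o(1/|\hbar|)$. The same then holds for each factor, and \eqref{norm} gives the claim.
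\end{proof}

\subsection{Changing the chamber}

\begin{lem}\label{lem:wall}
Let $\theta$ and $\theta'$ lie in two chambers with a common end point $\theta_0$. Then for every zero $b$ and every $i$, the distance $d_b(\ell_{v_i(\theta)},\ell_{v_i(\theta')})$ is exponentially small on $\Sigma_{\theta_0}$. If $Q$ is replaced by $Q-\hbar E$, this is uniform for bounded $E$.
\end{lem}

\begin{proof}
Fix a closed subsector of $\Sigma_{\theta_0}$. We may move $\theta$ and $\theta'$ as near to $\theta_0$ as we like. Near the $i$-th germ use the coordinate $\xi=\int_b^x\sqrt{Q_0}\,dx$, in which that germ is $\arg\xi=\theta$. Fix a small $r>0$, and let $0<t<r/2$.

Consider the path that follows the $\theta$-trajectory from $\xi=te^{i\theta}$ to $re^{i\theta}$, goes straight to $2re^{i\theta'}$, and then follows the $\theta'$-trajectory to $\infty$. Along it $\arg d\xi$ is near $\theta_0$, so Lemma~\ref{lem:WKB} applies. Thus non-zero solutions $Y\in\ell_{v_i(\theta)}$ and $\widetilde Y\in\ell_{v_i(\theta')}$ both satisfy \eqref{logder} between $te^{i\theta}$ and $re^{i\theta}$.

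Normalize both to be $1$ at the point $x_t$ where $\xi=te^{i\theta}$. Evaluating the Wronskian at $\xi=re^{i\theta}$ gives $[Y,\widetilde Y]=O(e^{-c/|\hbar|})$, with $c>0$ independent of $t$. Both norms at $b$ are at least $e^{-C|x_t-b|/|\hbar|}$. Now take $t$ small. All estimates are uniform in $E$.
\end{proof}

\begin{prop}\label{prop:persist}
Let $b$ be a zero of $Q_0$.
\begin{enumerate}
\item Whether $v_i(\theta)\sim v_j(\theta)$ holds does not depend on the regular direction $\theta$.
\item The relations $v_i(\theta)\sim v_{i+2}(\theta)$ and $v_{i+1}(\theta)\sim v_{i+3}(\theta)$ cannot both hold.
\end{enumerate}
\end{prop}

\begin{proof}
(1) It suffices to compare adjacent chambers, with $\theta$ and $\theta'$ near the common end point $\theta_0$. If $v_i(\theta)\sim v_j(\theta)$, then by Lemma~\ref{lem:wall} the distance $d_b(\ell_{v_i(\theta')},\ell_{v_j(\theta')})$ is exponentially small on the ray $\arg\hbar=\theta_0$. Lemma~\ref{lem:apart} gives $v_i(\theta')\sim v_j(\theta')$.

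(2) By \eqref{rotate} we have $v_i(\theta+2\pi)=v_{i+2}(\theta)-2$. Together with (1) and \eqref{shift}, this shows that $v_i\sim v_j$ implies $v_{i+2}\sim v_{j+2}$. So if both relations hold, then $v_j\sim v_{j+2}$ for all $j$. Hence there are independent solutions $Y$ and $\widetilde Y$ that span the lines at the two ends of every side of the cell. By \eqref{logder},
\begin{equation}\label{product}
4Q_0\,Y^2\widetilde Y^2\big/[Y,\widetilde Y]^2\longrightarrow1\qquad(\hbar\to0,\ \arg\hbar=\theta)
\end{equation}
locally uniformly on a small circle around $b$, with the points on critical trajectories removed. A small change of $\theta$ moves these points and keeps the $v_j$. So \eqref{product} is uniform on the whole circle. But its left-hand side is entire in $x$ and vanishes at $b$. This contradicts the mean value property.
\end{proof}

\subsection{Crossing a strip}

Fix a regular $\theta$ and a small $\epsilon>0$. Apply Lemma~\ref{lem:apart} to the two rays $\arg\hbar=\theta\pm(\pi/2-\epsilon)$, and call the resulting sequences $\sigma_+$ and $\sigma_-$.

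\begin{lem}\label{lem:strip}
Let $(j,k)$ be an interior side, with the cell of $b$ below it and the cell of $b'$ above it. Let $\ell$ be any line of solutions, depending on $\hbar$.
\begin{enumerate}
\item[$(+)$] Along $\sigma_+$: if $\ell$ is apart from $\ell_k$ at $b$, then $\ell$ is close to $\ell_j$ at $b'$.
\item[$(-)$] Along $\sigma_-$: if $\ell$ is apart from $\ell_j$ at $b$, then $\ell$ is close to $\ell_k$ at $b'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z=\int_b^{b'}\sqrt{Q_0}\,dx$, taken across the strip with the branch of $\Omega_j$. By \eqref{Yab},
$$
Y_j^{b'}=e^{(Z+o(1))/\hbar}\,Y_j^b,\qquad Y_k^{b'}=e^{-(Z+o(1))/\hbar}\,Y_k^b .
$$
With \eqref{norm} this gives
$$
\frac{d_{b'}(\ell,\ell_j)}{d_{b'}(\ell,\ell_k)}
=e^{2\re(Z/\hbar)+o(1/|\hbar|)}\;\frac{d_{b}(\ell,\ell_j)}{d_{b}(\ell,\ell_k)} .
$$
When one travels along the strip toward $j$, the zero $b$ is on the left. Hence $\im(e^{-i\theta}Z)<0$. There are finitely many strips, so for small $\epsilon$ the exponential factor is exponentially small along $\sigma_+$ and exponentially large along $\sigma_-$. Since all distances are at most $1$, both claims follow.
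\end{proof}

\section{Rigidity of coincidences}
\label{sect:rigidity}

Let $\delta$ be the least positive integer such that $a\sim a+\delta$ for some $a$. By \eqref{shift} we have $2\le\delta\le N$.

\begin{thm}[Rigidity]\label{thm:rigidity}
Either $\delta=2$, or $\sim$ is congruence modulo $\delta$. If, for some regular $\theta$, two opposite vertices of the cell of a double zero of $Q_0$ are equivalent, then $\delta=2$.
\end{thm}

We first locate some of the lines $\ell_a$ at zeros whose cell does not have $a$ as a vertex. We keep $\theta$ and $\sigma_\pm$ as above.

\begin{lem}\label{lem:short}
Let $(j,k)$ be a side of length less than $\delta$, with the cell of $b$ above it, and let $j<u<k$. Then at $b$ the line $\ell_u$ is close to $\ell_j$ along $\sigma_+$, and close to $\ell_k$ along $\sigma_-$.
\end{lem}

\begin{proof}
We use induction on the length. Let $u'$ be the largest vertex $\le u$ of the cell below $(j,k)$. At the zero of that cell, $\ell_u$ is close to $\ell_{u'}$ along $\sigma_+$, either because $u=u'$ or by induction. Since $0<k-u'<\delta$, we have $u'\not\sim k$. So $\ell_u$ is apart from $\ell_k$ there, and Lemma~\ref{lem:strip}$(+)$ applies. The argument for $\sigma_-$ is symmetric.
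\end{proof}

The next lemma makes no assumption on the length.

\begin{lem}\label{lem:long}
Let $(c,r)$ be a side with the cell of $b$ above it. The following hold at $b$.
\begin{enumerate}
\item The line $\ell_{c+1}$ is close to $\ell_r$ along $\sigma_-$.
\item Either $c+1\sim r$, or $\ell_{c+1}$ is close to $\ell_c$ along $\sigma_+$.
\item If the side is interior, then $\ell_{c+2}$ is close to $\ell_c$ along $\sigma_+$, or close to $\ell_r$ along $\sigma_-$.
\end{enumerate}
\end{lem}

\begin{proof}
If $r=c+1$ there is nothing to prove. Otherwise list the sides $(c,r_i)$ with
$$
r=r_0>r_1>\dots>r_m=c+1,
$$
and let $b_i$ be the zero of the cell above $(c,r_i)$. Thus $b_0=b$. For $i\ge1$ the cell of $b_i$ lies below $(c,r_{i-1})$, and $r_{i-1},c,r_i$ are consecutive vertices of it. Repeated use of Lemma~\ref{lem:strip} and \eqref{sides} gives two rules, for any line $\ell$ and any $i\ge1$.
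\begin{itemize}
\item[$(\mathrm R_+)$] Along $\sigma_+$: if $\ell$ is apart from $\ell_{r_{i-1}}$ at $b_i$, then $\ell$ is close to $\ell_c$ at $b$.
\item[$(\mathrm R_-)$] Along $\sigma_-$: if $\ell$ is apart from $\ell_c$ at $b_i$, then $\ell$ is close to $\ell_r$ at $b$.
\end{itemize}
Indeed, in $(\mathrm R_+)$ the line $\ell$ is close to $\ell_c$ at $b_{i-1}$. If $i\ge2$, it is therefore apart from $\ell_{r_{i-2}}$ there, and we continue. In $(\mathrm R_-)$ it is close to $\ell_{r_{i-1}}$ at $b_{i-1}$, hence apart from $\ell_c$ there, and we continue.

(1) Apply $(\mathrm R_-)$ with $i=m$.

(2) Suppose $c+1\not\sim r$, and take the largest $i$ with $r_i\not\sim r_{i-1}$. Then $\ell_{c+1}=\ell_{r_i}$, and $(\mathrm R_+)$ applies.

(3) Let $t$ be the vertex that follows $c+1$ in the cell of $b_m$. This cell is above the side $(c+1,t)$, and we apply (1) and (2) to that side.

Suppose first that $t\not\sim c$. By (1), $\ell_{c+2}$ is close to $\ell_t$ at $b_m$ along $\sigma_-$. So it is apart from $\ell_c$, and $(\mathrm R_-)$ applies.

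Suppose now that $t\sim c$. If $c+2\sim t$, then $\ell_{c+2}=\ell_c$ and we are done. Otherwise, by (2), $\ell_{c+2}$ is close to $\ell_{c+1}$ at $b_m$ along $\sigma_+$. The vertices $r_{m-1},c,c+1,t$ are consecutive, so Proposition~\ref{prop:persist}(2) gives $r_{m-1}\not\sim c+1$. Hence $\ell_{c+2}$ is apart from $\ell_{r_{m-1}}$ at $b_m$, and $(\mathrm R_+)$ applies.
\end{proof}

We now pass to statements about the relation $\sim$ alone.

\begin{prop}\label{prop:rules}
Let $(p,c)$ be an interior side, and let $C$ be the cell below it. Suppose that all other sides of $C$ have length less than $\delta$. For an integer $u\in[p,c]$, let $u^-$ be the largest vertex of $C$ that is $\le u$, and $u^+$ the smallest that is $\ge u$. Then for $u,v\in[p,c]$:
\begin{enumerate}
\item if $u\sim v$, then $u^-\sim v^-$ and $u^+\sim v^+$;
\item if $u$ is equivalent to a vertex of $C$, then $u$ is a vertex of $C$;
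\item if $u\sim c+1$, then $u\sim p$ or $u^-\sim c$;
\item if $u\sim c+2$, then $u^-\sim c$ or $u^+\sim p$.
\end{enumerate}
\end{prop}

\begin{proof}
We work at the zero of $C$. By Lemma~\ref{lem:short}, $\ell_u$ is close to $\ell_{u^-}$ along $\sigma_+$ and to $\ell_{u^+}$ along $\sigma_-$. By the choice of $\sigma_\pm$, two vertices of $C$ whose lines are close along either sequence are equivalent. This proves (1). In (2) we obtain $u^-\sim u^+$ from (1), so $u^-=u^+$ by \eqref{sides}. Finally, $C$ is above $(c,p+N)$, so (3) and (4) follow from parts (2) and (3) of Lemma~\ref{lem:long}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Assume $\delta\ge3$, and let $A=\{a:a\sim a+\delta\}$. If $A=\bZ$, then $\sim$ is congruence modulo $\delta$, by the minimality of $\delta$. Suppose that $A\neq\bZ$. Then $A$ is one residue class modulo $2$, by \eqref{shift}. Also $\delta<N$. Since $a\sim a+\delta$ implies $a+\delta\sim a+N$, we get $\delta\le N/2$.

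Fix a regular $\theta$. By \eqref{rotate}, the dissection for $\theta+\pi$ is that for $\theta$ with all labels lowered by one. So \eqref{sides} and Proposition~\ref{prop:rules} hold, for the dissection of $\theta$, both for $\sim$ and for the translate of $\sim$ by one. Every pair $a,a+\delta$ is related by exactly one of these two relations. In particular, no side has length $\delta$.

An interior side can be written as $(j,k)$ or as $(k,j+N)$, and one of the two lengths is at least $N/2\ge\delta$. Choose an interior side $(p,c)$ of minimal length subject to $c-p\ge\delta$. Then $c-p>\delta$, and the cell $C$ below it satisfies the hypothesis of Proposition~\ref{prop:rules}. Put
$$
u=c+1-\delta,\qquad\text{so that}\qquad p<u-1<u+1<c .
$$
Of the two relations, let $\approx$ be the one with $u\approx c+1$, and let $\approx'$ be the other. Thus $a\approx a'$ is equivalent to $a+1\approx'a'+1$, and also to $a-1\approx' a'-1$. We have
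$$
u-1\approx'c,\qquad u-1\not\approx c,\qquad u\approx c+1,\qquad u+1\approx'c+2 .
$$
The numbers below refer to Proposition~\ref{prop:rules}.

Since $u-1\approx' c$, part (2) shows that $u-1$ is a vertex of $C$. Hence $u^-$ is $u-1$ or $u$. In both cases $u^-\not\approx c$, in the second because $0<c-u<\delta$. So (3) gives $u\approx p$. By (2), $u$ is a vertex of $C$. Translating by one, we also get $u+1\approx'p+1$.

Next, $(u+1)^-$ is $u$ or $u+1$. Its distance from $c$ is positive and less than $\delta$, so $(u+1)^-\not\approx'c$. Hence (4) gives $(u+1)^+\approx'p$. By (1),
$$
(p+1)^+\approx'(u+1)^+\approx'p .
$$
But $p$ and $(p+1)^+$ are the ends of a side of $C$. This contradicts \eqref{sides} and proves the first assertion.

For the second assertion, let $v_0(\theta)\sim v_2(\theta)$ at a double zero. Proposition~\ref{prop:persist}(1) for $\theta+\pi$, together with \eqref{rotate}, gives $v_1(\theta)-1\sim v_3(\theta)-1$. If $\sim$ were a congruence, then $v_1(\theta)\sim v_3(\theta)$, contrary to Proposition~\ref{prop:persist}(2). So $\delta=2$.
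\end{proof}

\section{Proof of the main theorem}
\label{sect:proof}

\subsection{Eigenvalues attached to a chamber}
\label{sub:eigen}

In this subsection and the next we assume $\omega=1$ and $V_1(0)=0$. This is achieved by rescaling $x$, dividing \eqref{Sch} by a constant, and shifting $E$. We take $Q=V-\hbar E$, where $E$ is a parameter in a small closed disc $D$ centered at $2n+1$. Then $Q_0=V_0$ has a double zero at $0$, and it has another zero because $d\ge3$.

Near $0$ choose $\sqrt{V_0}=x+O(x^2)$. On two opposite critical $\theta$-trajectories from $0$, the integral $\int_0^x\sqrt{V_0}\,dx$ has argument $\theta$. We call them $\gamma_+$ and $\gamma_-$; they are tangent to $\pm e^{i\theta/2}$. For $\theta$ in a chamber $I$, let $a_\pm(I)$ be the vertices to which they tend.

\begin{prop}\label{prop:eigen}
For small $\hbar\in\Sigma_I$ there is a unique $E^I(\hbar)\in D$ at which $\ell_{a_+(I)}=\ell_{a_-(I)}$. The function $E^I$ is holomorphic, and it has $\hE_n$ as its Gevrey-$1$ asymptotic expansion on $\Sigma_I$. In particular $\rho_n<\infty$.
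\end{prop}

\begin{proof}
\emph{Existence and uniqueness.} Fix $\theta\in I$ and a closed subsector of $\Sigma_\theta$, and put $z=x/\hbar^{1/2}$. Let $R$ be large. On the part of $\gamma_\pm$ where $|z|\ge R$, both $Q/V_0-1$ and $\hbar Q'Q^{-3/2}$ are $O(R^{-2})$ for small $\hbar$, so Lemma~\ref{lem:WKB} applies. Normalize $Y_\pm\in\ell_{a_\pm(I)}$ so that $(Y_\pm,\partial_zY_\pm)$ is a unit vector at $z=0$. In the variable $z$ the equation converges locally uniformly to
\begin{equation}\label{Weber}
\partial_z^2y=(z^2-E)y .
\end{equation}
Thus $Y_\pm$ is bounded for $|z|\le R$. Integrating its logarithmic derivative, we obtain constants $c,C,r>0$ such that
\begin{equation}\label{gauss}
|Y_\pm|+|\partial_zY_\pm|\le Ce^{-c|z|^2}\qquad\text{on }\gamma_\pm\cap\{|x|\le r\}.
\end{equation}
For small $r$, these arcs lie in a closed subsector of $|\arg(\pm z)|<\pi/4$.

Every limit of $Y_\pm$ along a sequence $\hbar\to0$ is therefore a non-zero solution of \eqref{Weber} that decays as $z\to\pm\infty$. So it is a multiple of $U(\pm z)$, where $U$ is the parabolic cylinder function that decays at $+\infty$. It satisfies
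$$
\frac{U'(0)}{U(0)}=-2\,\frac{\Gamma\big((3-E)/4\big)}{\Gamma\big((1-E)/4\big)} .
$$
Let $m(E)$ be this quotient if $n$ is even, and its reciprocal if $n$ is odd. Then $m$ is holomorphic on $D$, and its only zero there is a simple zero at $2n+1$. Define $m_\pm^I(E,\hbar)$ in the same way from $\partial_zY_\pm/Y_\pm$ at $z=0$. We have shown that
$$
\Delta^I:=m^I_+-m^I_-\longrightarrow 2m\qquad\text{uniformly on }D .
$$
By Rouch\'e's theorem, $\Delta^I$ has exactly one zero $E^I(\hbar)$ in $D$. It is holomorphic in $\hbar$ and tends to $2n+1$.

\emph{The expansion.} Truncate \eqref{formal} and $\hE_n$ after the order $\hbar^K$, and call the results $\varphi$ and $E^{(K)}$. The remainder $\chi=(-\partial_z^2+V/\hbar-E^{(K)})\varphi$ is bounded on our two arcs by $|\hbar|^K|e^{-z^2/2}|$ times a polynomial in $|z|$. Take $E=E^I(\hbar)$ and $Y=Y_+$, so that \eqref{gauss} holds for $Y$ on both arcs. Integration by parts along their union gives
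$$
\big(E^I-E^{(K)}\big)\int Y\varphi\,dz=\int Y\chi\,dz+\text{(boundary terms)} .
$$
The boundary terms are exponentially small, and the integral on the right is $O(\hbar^K)$. By dominated convergence, $|\int Y\varphi\,dz|$ tends to a non-zero multiple of $\int_\bR H_n^2e^{-z^2}dz$. Hence $E^I=E^{(K)}+O(\hbar^K)$ for every $K$.

\emph{The Gevrey estimate.} Let $I$ and $I'$ be chambers with a common end point $\theta_0$. By Lemma~\ref{lem:wall}, $\Delta^I-\Delta^{I'}$ is exponentially small on $\Sigma_I\cap\Sigma_{I'}=\Sigma_{\theta_0}$, uniformly in $E$; the passage from $x$ to $z$ costs only a power of $\hbar$. Since the zero of $m$ is simple, $E^I-E^{I'}$ is exponentially small there too.

Adding $2\pi$ to $\theta$ and to $\arg\hbar$ leaves the equation unchanged and exchanges $\gamma_+$ with $\gamma_-$. Therefore
\begin{equation}\label{periodic}
E^{I+2\pi}(e^{2\pi i}\hbar)=E^I(\hbar).
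\end{equation}
So we have bounded holomorphic functions on finitely many sectors that cover a punctured disc, and their differences are exponentially small on the overlaps. The Ramis--Sibuya theorem \cite{Ba} states that such functions have a common Gevrey-$1$ asymptotic expansion. That expansion is $\hE_n$.
\end{proof}

\subsection{From an entire Borel transform to convergence}

It is clear that (a) implies (b). We prove the converse.

Suppose $\rho_n=0$. Then $B(t)=\sum_{k\ge1}E_{n,k}t^{k-1}/(k-1)!$ is entire. The sector $\Sigma_I$ has opening greater than $\pi$. So by Watson's theorem on Borel summation \cite{Ba}, $B$ grows at most exponentially along each ray $\arg t=\theta\in I$, and
$$
E^I(\hbar)=E_{n,0}+\int_0^{e^{i\theta}\infty}e^{-t/\hbar}B(t)\,dt,\qquad\hbar\in\Sigma_\theta .
$$
Let $I$ and $I'$ have the common end point $\theta_0$, and take $\theta\in I$ and $\theta'\in I'$ near $\theta_0$. In the difference of the two integrals we may replace the parts with $|t|\le T$ by an arc of $|t|=T$. As $T$ is arbitrary,
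\begin{equation}\label{super}
E^I-E^{I'}=O(e^{-T/|\hbar|})\quad\text{for every }T>0,\text{ on the ray }\arg\hbar=\theta_0 .
\end{equation}

Choose points $x_\pm$ far out in the directions of the vertices $a_\pm(I')$ for $\theta_0$. For all $\theta$ in a small interval $I_0$ around $\theta_0$, the $\theta$-trajectory from $x_\pm$ tends to the vertex $a_\pm(I')$ and stays away from the zeros of $V_0$. By Lemma~\ref{lem:WKB}, we can normalize $X_\pm\in\ell_{a_\pm(I')}$ by $X_\pm(x_\pm)=1$, and then $\hbar X_\pm'(x_\pm)$ is bounded. By Gr\"onwall's inequality, the function $w(E,\hbar)=[X_+,X_-]$ is holomorphic and $O(e^{C/|\hbar|})$ on $D\times\Sigma_{I_0}$.

Now $w$ vanishes at $E=E^{I'}(\hbar)$. The function $f(\hbar)=w(E^I(\hbar),\hbar)$ is defined on $\Sigma_{I\cap I_0}$, which has opening greater than $\pi$. By \eqref{super} and Cauchy's estimate for $\partial_Ew$, its indicator is $-\infty$ at $\theta_0$. Lemma~\ref{lem:PL} gives $f\equiv0$. The uniqueness in Proposition~\ref{prop:eigen} then gives $E^I=E^{I'}$.

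By \eqref{periodic}, the functions $E^I$ glue to a bounded holomorphic function on a punctured disc. Its Taylor series is $\hE_n$, which proves (a).

\subsection{Convergence and elementary solutions}

We start with a computation, valid both for numerical $\hbar\neq0$ and over $\bC((\hbar))$. The function \eqref{elementary} solves \eqref{Sch} if and only if
\begin{equation}\label{Riccati}
V-F^2=\hbar E-\hbar F'-2\hbar F\,\frac{P'}{P}+\hbar^2\frac{P''}{P}.
\end{equation}
Equivalently, $LP=EP$, where
\begin{equation}\label{L}
L=-\hbar\frac{d^2}{dx^2}+2F\frac{d}{dx}+F'+\frac{V-F^2}{\hbar}.
\end{equation}
Comparing degrees in \eqref{Riccati}, we find that $d=2\deg F$ and $\deg(V-F^2)<\deg F$. Thus $F$ is the polynomial part of one of the two branches of $\sqrt V$ at $\infty$. In particular $F$ is holomorphic in $\hbar$, and $\deg F\ge2$.

\begin{proof}[Proof that {\rm(a)} implies {\rm(c)}]
Let $E(\hbar)$ be the sum of $\hE_n$, and let $I$ be a chamber. The Gevrey-$1$ expansion of $E-E^I$ is zero on a sector of opening greater than $\pi$. So $E=E^I$ by Watson's lemma.

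Now take $Q=V-\hbar E(\hbar)$, which is holomorphic at $\hbar=0$. For this $Q$ we have $a_+(I)\sim a_-(I)$, and these are opposite vertices of the cell of the double zero $0$. Theorem~\ref{thm:rigidity} gives $\delta=2$. By Lemma~\ref{lem:elementary}, there is a solution of the form \eqref{elementary} for every small $\hbar\ne0$.

The same branch $F$ and the same degree $J$ of $P$ occur for uncountably many $\hbar$. For polynomials of degree at most $J$, the equation $(L-E)P=0$ is a finite linear system with coefficients meromorphic in $\hbar$. Its minors of size $J+1$ vanish at uncountably many points, hence identically. So it has a non-zero solution $P$ that is holomorphic in $\hbar$.
\end{proof}

\begin{proof}[Proof that {\rm(c)} implies {\rm(a)}]
Let $J=\deg P$. Restrict $L$ to polynomials of degree at most $J$, and discard the terms of higher degree. We obtain a square matrix with meromorphic entries that has $\hE_n$ as an eigenvalue. A formal power series that is algebraic over the field of convergent Laurent series is convergent, by Puiseux's theorem.
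\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:main}]
We have found $F$ and $P$ holomorphic in $\hbar$. After dividing by a power of $\hbar$, we may assume $P(x,0)\not\equiv0$. Setting $\hbar=0$ in \eqref{Riccati} gives $V_0=F(x,0)^2$. Hence $\omega':=F'(0,0)$ equals $\pm\omega$.

Substitute $x=(\hbar/\omega')^{1/2}z$ in \eqref{elementary}, and divide by a power of $\hbar^{1/2}$. The result has the form \eqref{formal}, with $n':=\deg P_0\le J$. Comparing the constant terms of the energy gives $(2n'+1)\omega'=(2n+1)\omega$. So $\omega'=\omega$ and $n=n'\le J$.

Finally, since $\deg F\ge2$, equation \eqref{Riccati} gives
$$
\frac{V-F^2}{2F}=-\Big(J+\frac d4\Big)\frac\hbar x+O(x^{-2}),
$$
which is \eqref{residue}.
\end{proof}

\section{The tilted double well, the sextic, and resonance}
\label{sect:examples}

The substitution just used has the following consequence. Let $F$, $P$ and $E$ be holomorphic in $\hbar$, with $F(0,0)=0$ and $F'(0,0)=\omega$, and suppose that \eqref{elementary} solves \eqref{Sch}. Then $E$ is the series $\hE_n$ that has the same constant term.

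\subsection{The tilted double well}

Let $V=x^2(1-x)^2-\zeta\hbar(1-2x)$ and $\omega=1$. Then $F=x(1-x)$, and \eqref{L} becomes
$$
L=-\hbar\frac{d^2}{dx^2}+2x(1-x)\frac d{dx}+(1-\zeta)(1-2x).
$$
If $\hE_n$ converges, the top coefficient of $LP=EP$ gives $J=\zeta-1$. Since $J\ge n$, the number $\zeta-n$ is a positive integer.

Conversely, let $\zeta$ be a positive integer. Then $L$ preserves the polynomials of degree less than $\zeta$. At $\hbar=0$ it is triangular on them, with the simple eigenvalues $2n+1-\zeta=E_{n,0}$ for $0\le n<\zeta$. These eigenvalues and their eigenvectors extend holomorphically in $\hbar$. So $\hE_n$ converges for these $n$.

\subsection{The sextic oscillator}

Let $V=x^2(1+x^2)^2-(2\mu+3)\hbar x^2$ and $\omega=1$. Then $F=x+x^3$, and
$$
L=-\hbar\frac{d^2}{dx^2}+2(x+x^3)\frac d{dx}+1-2\mu x^2 .
$$
Every eigenpolynomial of $L$ has degree $\mu$, so convergence requires $\mu$ to be a non-negative integer. Since $L$ preserves parity, an eigenpolynomial also has the parity of $\mu$.

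For such $\mu$, the operator $L$ preserves the polynomials of that parity and of degree at most $\mu$. At $\hbar=0$ it has on them the simple eigenvalues $2n+1$, where $0\le n\le\mu$ and $n\equiv\mu\bmod2$. So exactly these levels have a convergent series.

\subsection{Ackerberg--O'Malley resonance}

\begin{proof}[Proof of Corollary~\ref{cor:AO}]
One direction is trivial. For the other, put $\psi=y\exp(-\frac1{2\hbar}\int_0^xf\,dx)$. This turns \eqref{AO} into \eqref{Sch} with
$$
V=\tfrac14f^2-\tfrac12\hbar f'-\hbar g,\qquad E=0,\qquad\omega=\tfrac12f'(0,0).
$$
Condition \eqref{assumption} holds. A non-zero solution $y\in\bC[[x,\hbar]]$ gives a solution of the form \eqref{formal}, after substituting $x=(\hbar/\omega)^{1/2}z$ and dividing by a power of $\hbar^{1/2}$. So $\hE_n=0$ for some $n$, and this series converges.

Theorem~\ref{thm:main} gives a solution \eqref{elementary} with $F$ and $P$ holomorphic in $\hbar$. Since $\deg_xg<\deg_xf$, the polynomial parts of $\sqrt V$ are $\pm f/2$. The condition $F'(0,0)=\omega$ selects $F=f/2$. Therefore $y=P$ solves \eqref{AO}.
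\end{proof}

\begin{thebibliography}{99}

\bibitem{AO}
R.~C.~Ackerberg and R.~E.~O'Malley, \emph{Boundary layer problems exhibiting resonance}, Stud. Appl. Math. \textbf{49} (1970), 277--295.

\bibitem{Ba}
W.~Balser, \emph{Formal power series and linear systems of meromorphic ordinary differential equations}, Springer, 2000.

\bibitem{BW}
C.~M.~Bender and T.~T.~Wu, \emph{Anharmonic oscillator}, Phys. Rev. \textbf{184} (1969), 1231--1260.

\bibitem{Ci}
G.~M.~Cicuta, \emph{On the convergence of the usual perturbative expansions}, arXiv:hep-th/9701108.

\bibitem{DDP}
E.~Delabaere, H.~Dillinger and F.~Pham, \emph{Exact semiclassical expansions for one-dimensional quantum oscillators}, J. Math. Phys. \textbf{38} (1997), 6126--6184.

\bibitem{Dy}
F.~J.~Dyson, \emph{Divergence of perturbation theory in quantum electrodynamics}, Phys. Rev. \textbf{85} (1952), 631--632.

\bibitem{EG}
A.~Eremenko and A.~Gabrielov, \emph{Analytic continuation of eigenvalues of a quartic oscillator}, Comm. Math. Phys. \textbf{287} (2009), 431--457.

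\bibitem{FS}
A.~Fruchard and R.~Sch\"afke, \emph{Overstability and resonance}, Ann. Inst. Fourier \textbf{53} (2003), 227--264.

\bibitem{GMN}
D.~Gaiotto, G.~W.~Moore and A.~Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. \textbf{234} (2013), 239--403.

\bibitem{HaS}
E.~Harrell and B.~Simon, \emph{The mathematical theory of resonances whose widths are exponentially small}, Duke Math. J. \textbf{47} (1980), 845--902.

\bibitem{HS}
I.~W.~Herbst and B.~Simon, \emph{Some remarkable examples in eigenvalue perturbation theory}, Phys. Lett. B \textbf{78} (1978), 304--306.

\bibitem{Ja}
A.~Jaffe, \emph{Divergence of perturbation theory for bosons}, Comm. Math. Phys. \textbf{1} (1965), 127--149.

\bibitem{KSTU}
C.~Koz\c{c}az, T.~Sulejmanpasic, Y.~Tanizaki and M.~\"Unsal, \emph{Cheshire Cat resurgence, self-resurgence and quasi-exact solvable systems}, arXiv:1609.06198.

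\bibitem{Le}
B.~Ya.~Levin, \emph{Lectures on entire functions}, Amer. Math. Soc., 1996.

\bibitem{Si}
Y.~Sibuya, \emph{Global theory of a second order linear ordinary differential equation with a polynomial coefficient}, North-Holland, 1975.

\bibitem{Si2}
Y.~Sibuya, \emph{A theorem concerning uniform simplification at a transition point and the problem of resonance}, SIAM J. Math. Anal. \textbf{12} (1981), 653--668.

\bibitem{Sim}
B.~Simon, \emph{Coupling constant analyticity for the anharmonic oscillator}, Ann. Physics \textbf{58} (1970), 76--136.

\bibitem{St}
K.~Strebel, \emph{Quadratic differentials}, Springer, 1984.

\bibitem{SU}
T.~Sulejmanpasic and M.~\"Unsal, \emph{Aspects of perturbation theory in quantum mechanics: the BenderWu Mathematica package}, arXiv:1608.08256.

\bibitem{Tu}
A.~V.~Turbiner, \emph{One-dimensional quasi-exactly solvable Schr\"odinger equations}, arXiv:1603.02992.

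\end{thebibliography}

\end{document}
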